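\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\p}{\partial}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Non-uniqueness for the periodic cubic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic Schr\"odinger equation, defocusing or focusing, on $\T^d$ with $d\ge2$. Weak solutions are taken in $L^3_{t,x}$, so that the nonlinearity is an integrable function. We prove that every datum in $H^s$, $s>1/2$, and in particular every smooth datum, has infinitely many such solutions. For $d\geq3$ they are continuous in time with values in $L^2$, and their mass can be prescribed. Uniqueness therefore fails even among solutions that conserve mass. The proof adapts the spatially homogeneous, temporally intermittent convex integration scheme of Li, Qu, Zeng and Zhang for compressible fluids. Its building blocks are free waves with many Fourier modes, which are forced only at the instants when they refocus.
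\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background}

The subject of this paper is the cubic nonlinear Schr\"odinger equation (NLS for short)
\begin{equation}\label{NLS}
 i\p_tu+\Delta u=\kappa|u|^2u
\end{equation}
on the torus $\T^d=(\R/2\pi\Z)^d$, $d\ge2$. Here $u$ is complex valued, and $\kappa=1$ (defocusing) or $\kappa=-1$ (focusing). Smooth solutions conserve the mass $\|u(t)\|_{L^2}^2$ and the energy.

Bourgain \cite{B93} proved local well-posedness in $H^s(\T^2)$ for $s>0$ and in $H^s(\T^3)$ for $s>1/2$. In that theory, uniqueness holds in an auxiliary space. The question whether the auxiliary space can be dropped is known, after Kato \cite{K95}, as unconditional uniqueness. On the circle, Guo--Kwon--Oh \cite{GKO13} proved it in $C_tH^{1/6}_x$, the largest such Sobolev class in which $|u|^2u$ is always integrable. In higher dimensions it is known under suitable positive Sobolev regularity, see Herr--Sohinger \cite{HS19} and Kishimoto \cite{Ki21}.

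In the opposite direction, Christ \cite{C05} found nonzero solutions with zero datum in $C_tH^s(\T)$, $s<0$, for a renormalized cubic equation. His solutions are so rough that the cubic term has to be defined through a limit of Fourier truncations.

For fluid equations, non-unique weak solutions with integrable nonlinearity are produced by convex integration, starting with De Lellis--Sz\'ekelyhidi \cite{DS09}. Buckmaster--Vicol \cite{BV19} overcame viscosity by spatial intermittency, and Cheskidov--Luo \cite{CL22} introduced temporal intermittency for the Navier--Stokes equations. Li--Qu--Zeng--Zhang \cite{LQZZ22} then treated hypo-viscous compressible flow. Their building blocks are spatially homogeneous, are intermittent in time, and have disjoint temporal supports.

Convex integration has recently reached dispersive equations. We refer to Pathak \cite{Pa26} for the stationary KdV equation, to Gismondi--Ma--Pathak--Radu \cite{GMPR26} for the generalized KdV equations, and to Peng \cite{Pe26} for the cubic NLS on the circle. The last two papers identify the dispersive term as the obstruction to the usual intermittent schemes, and they obtain non-uniqueness in classes of singular solutions.

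These works leave a basic question open: \emph{is a distributional solution of \eqref{NLS} with $|u|^2u\in L^1_{t,x}$ determined by its initial datum, at least when the datum is smooth and the mass is conserved?}

\subsection{Main results}

We show that the answer is negative. All statements hold for both signs of $\kappa$.

\begin{definition}[Weak solutions]\label{Def}
Let $I$ be a closed interval. A weak solution of \eqref{NLS} on $I$ is a function
\[
u\in L^3_{\rm loc}(I\times\T^d)\cap C(I;H^{-1}(\T^d))
\]
that satisfies \eqref{NLS} in the sense of distributions in the interior of $I\times\T^d$.
\end{definition}

The Fourier coefficients of a weak solution are locally absolutely continuous on $I$. Hence Duhamel's formula holds, and two weak solutions on adjacent intervals that agree at the common endpoint can be concatenated.

\begin{theorem}[Non-uniqueness with conserved mass]\label{Thm-cons}
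Let $d\ge3$, $s>1/2$ and $\varphi\in H^s(\T^d)\setminus\{0\}$. Then \eqref{NLS} has infinitely many weak solutions $u\in C(\R;L^2(\T^d))$ with
\[
u(0)=\varphi,\qquad \|u(t)\|_{L^2}=\|\varphi\|_{L^2}\quad\text{for all }t\in\R .
\]
\end{theorem}

This follows from a more general statement, in which the mass and the final state are both prescribed.

\begin{theorem}\label{Thm-mass}
Let $d\ge3$, $s>1/2$, $T>0$ and $\varphi_0,\varphi_T\in H^s(\T^d)$. Let $e\in C([0,T])$ be positive on $(0,T)$, with $e(0)=\|\varphi_0\|_{L^2}^2$ and $e(T)=\|\varphi_T\|_{L^2}^2$. Then there are infinitely many weak solutions $u\in C([0,T];L^2(\T^d))$ such that
\[
u(0)=\varphi_0,\qquad u(T)=\varphi_T,\qquad \|u(t)\|_{L^2}^2=e(t)\quad\text{for all }t\in[0,T].
\]
\end{theorem}

If the mass is not prescribed, weak solutions can follow any given curve, and dimension two is included.

\begin{theorem}[Density of weak solutions]\label{Thm-dense}
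Let $d\ge2$ and $s>1/2$. Let $\wt{u}\in C([0,T];L^2(\T^d))$ satisfy $\wt u(0),\wt u(T)\in H^s$. For all $\ve,\vs>0$ there is a weak solution $u$ on $[0,T]$ with the following properties.
\begin{enumerate}
\item[(i)] Endpoints: $u(0)=\wt u(0)$ and $u(T)=\wt u(T)$.
\item[(ii)] Regularity: $u\in C([0,T];H^r)$ for every $r<0$, and also for $r=0$ if $d\ge3$.
\item[(iii)] Approximation: $\|u-\wt u\|_{C_tH^{-\vs}_x}\le\ve$, and $\|u-\wt u\|_{C_tL^2_x}\le\ve$ if $d\ge3$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Non-uniqueness in two dimensions]\label{Cor-2D}
Every datum in $H^s(\T^2)$, $s>1/2$, has infinitely many weak solutions on $\R$. There are nonzero weak solutions on $\R\times\T^2$ with compact support in time.
\end{corollary}

\noindent{\bf Comments on the main results.}

\smallskip
$(i)$ {\bf The solution class.} The cubic term is the pointwise product, with no renormalization. We know of no earlier example of non-uniqueness for \eqref{NLS} from smooth data in such a class. For $d=3$ the admissible data include the energy space, and they all lie in the range of well-posedness of \cite{B93}. Thus continuity in $L^2$, Duhamel's formula and conservation of mass together do not single out Bourgain's solution.

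\smallskip
$(ii)$ {\bf The integrability exponent.} Theorem \ref{Thm-dense} is false with $L^4_{t,x}$ in place of $L^3_{t,x}$. Indeed, let $u\in L^4_{t,x}$ be a weak solution and let $P_n$ be the Fej\'er means. Then
\[
\|P_nu(t)\|_{L^2}^2-\|P_nu(0)\|_{L^2}^2=2\kappa\int_0^t\operatorname{Im}\langle P_n(|u|^2u),P_nu\rangle\,dt'\longrightarrow0 .
\]
So the mass is conserved, and the zero datum has only the zero solution.

\smallskip
$(iii)$ {\bf What is not proved.} We do not claim that the solutions have finite energy, or bounded mass when $d=2$. The construction needs two periodic directions, so it covers neither $\T$ nor $\R^d$.

\subsection{Distinctions between the dispersive and viscous cases}

Three ideas come from \cite{LQZZ22}. The building blocks are spatially homogeneous and temporally intermittent. An amplitude that may not depend on a space variable is defined by a norm of the error in that variable. Different building blocks are separated by temporal shifts. The temporal corrector goes back to \cite{CL22}. Three features of \eqref{NLS} require further ideas.

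\smallskip
$(i)$ {\bf The residual.} The nonlinearity is not a divergence, so fast oscillation does not make an error small. Every oscillatory term has to be absorbed by $i\p_t+\Delta$ itself. The useful low-frequency term comes from a resonant rectangle of frequencies with one vertex at low frequency. This mechanism is familiar from \cite{CKSTT10,CDS10}, and the idea of replacing a force by interactions at higher frequencies is in \cite{C05}.

\smallskip
$(ii)$ {\bf The linear term.} Temporal intermittency alone does not control $i\p_t+\Delta$, because switching on a plane wave costs its full amplitude in $L^1_{t,x}$. We use instead a free wave in one variable with $N$ equal modes and unit mass. It is bounded in $L^4_{t,x}$, but it periodically refocuses to a comb whose $L^{3/2}_x$ norm is $O(N^{-1/6})$. This is the Talbot effect, see \cite{BK96}. A temporal corrector moves all the forcing of the wave to these instants. Its envelope can then be changed at an arbitrarily small cost.

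\smallskip
$(iii)$ {\bf The amplitudes.} The forcing is cheap only in $L^p$ with $p<2$, in the direction of the wave. On the other hand, only two of our three interacting waves can be modulated in that direction. Cancelling an error with a perturbation bounded in $L^3$ then requires the error to be in $L^{3/2}$. The scheme closes because $3/2<2$.

\medskip
\noindent{\bf Organization.} The main iteration is stated in \S\ref{Sec-iter}. The perturbation is built in \S\ref{Sec-pert} and estimated in \S\ref{Sec-res}. The main results are proved in \S\ref{Sec-proof}. None of the cited results is used in the proofs.

\medskip
\noindent{\bf Notations.} Tori carry the normalized measure, and $Q=(0,T)\times\T^d$. We set
\[
L=i\p_t+\Delta,\qquad \cN(u)=|u|^2u,\qquad \E[u]=Lu-\kappa\,\cN(u).
\]
The variables $x_1,x_2$ play a special role. We put $j^*=3-j$ for $j\in\{1,2\}$, and collect the other variables in $z=(t,x_3,\dots,x_d)$, so that $z=t$ if $d=2$. The \emph{$z$-support} of a function is the projection of its support to the variables $z$. Finally, $L^3=L^3(Q)$.

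\section{Main iteration}\label{Sec-iter}

We first define the norm in which the residual $\E[u]$ is measured. For $f\in L^1(Q)$ and $j\in\{1,2\}$, expand $f=\sum_{k\in\Z}f_k(z,x_j)e^{ikx_{j^*}}$ and set
\begin{equation}\label{norm}
\|f\|_{(j)}=\sum_{k\in\Z}\int\|f_k(z,\cdot)\|_{L^{3/2}(\T)}\,dz .
\end{equation}
Let $X$ be the sum of the two resulting Banach spaces, with the norm
\[
\|f\|_X=\inf\big\{\|f'\|_{(1)}+\|f''\|_{(2)}:\ f=f'+f''\big\}.
\]
Then $\|f\|_{L^1(Q)}\le\|f\|_X$. Multiplication by $e^{i\vartheta(t)}$, with $\vartheta$ real, is an isometry of $X$.

We also use the norm
\[
[f]_j=\sum_{m=0}^2\|\p_{x_{j^*}}^mf\|_{L^\infty(Q)},
\]
which involves no derivatives in $t$ or $x_j$ and satisfies $[ff']_j\le C[f]_j[f']_j$. Since $|f_k|\le[f]_j/\max(1,k^2)$, every $g$ independent of $x_{j^*}$ obeys
\begin{equation}\label{prod}
\|gf\|_{(j)}\le C[f]_j\int\|g(z,\cdot)\|_{L^{3/2}(\T)}\,dz .
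\end{equation}
In particular $\|f\|_{(j)}\le CT[f]_j$. H\"older's inequality and the Cauchy--Schwarz inequality in $k$ give
\begin{equation}\label{emb}
\|f\|_{(1)}\le C_s\|f\|_{L^1_tH^s_x},\qquad s>1/2 .
\end{equation}

\begin{theorem}[Main iteration]\label{Thm-iter}
Let $d\ge2$, $u\in C^\infty(Q)$, $R\in X$ and $\ve,\vs>0$. Let $\eta:(0,T)\to(0,\infty)$ be continuous. Then there is $w\in C_c^\infty(Q)$ such that
\begin{align}
&\|\E[u+w]-\E[u]+R\|_X\le\ve,\label{it1}\\
&\|w\|_{L^3}\le12\|R\|_X^{1/3}+\ve,\label{it2}\\
&\|w(t)\|_{H^{-\vs}}\le\eta(t)\quad\text{for all }t\in(0,T).\label{it3}
\end{align}
If $d\ge3$, one can also require
\begin{equation}\label{it4}
\|w(t)\|_{L^2}\le\eta(t)\quad\text{for all }t\in(0,T).
\end{equation}
\end{theorem}

The bound \eqref{it2} involves no derivatives of $u$ or $R$. The parameters of the construction can therefore be chosen one after another, and no mollification of $u$ is needed. The function $u$ may be unbounded near $t=0$ and $t=T$, but its size enters only on a compact time interval.

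\section{Construction of the perturbation}\label{Sec-pert}

\subsection{Spatial building blocks}

For $N\in\mathbb N$ let
\[
\theta(\tau,y)=\theta_N(\tau,y)=N^{-1/2}\sum_{n=1}^Ne^{i(ny-n^2\tau)},\qquad(\tau,y)\in\T^2 .
\]
Five expressions in $\theta$ will occur:
\[
\Pi_1(\theta)=\theta,\quad \Pi_2(\theta)=\bar\theta,\quad \Pi_3(\theta)=\theta^2,\quad \Pi_4(\theta)=|\theta|^2-1,\quad \Pi_5(\theta)=|\theta|^2\theta .
\]
We call an exponential $e^{i(ny-m\tau)}$, $n,m\in\Z$, \emph{non-resonant} if $m\ne n^2$.

\begin{lemma}\label{Lem-theta}
The function $\theta$ has the following properties.
\begin{enumerate}
\item[(a)] Each $\Pi_p(\theta)$ equals $c_p\theta$ plus a finite linear combination of non-resonant exponentials, where $0\le c_p\le2$.
\item[(b)] $\|\theta(\tau,\cdot)\|_{L^2(\T)}=1$ for every $\tau$, and $\|\theta\|_{L^4(\T^2)}^4\le2$.
\item[(c)] If $\operatorname{dist}(\tau,2\pi\Z)\le N^{-2}$, then $\|\theta(\tau,\cdot)\|_{L^{3/2}(\T)}\le CN^{-1/6}$.
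\end{enumerate}
\end{lemma}

\begin{proof}
(a) Clearly $c_1=1$. Expand the other products with indices $n_1,n_2,n_3\in\{1,\dots,N\}$. For $\bar\theta$, $\theta^2$, $|\theta|^2$ and $|\theta|^2\theta$, the number $m-n^2$ equals respectively
\[
-2n_1^2,\qquad -2n_1n_2,\qquad 2n_2(n_1-n_2),\qquad -2(n_1-n_2)(n_3-n_2).
\]
The first two never vanish. The third vanishes only for $n_1=n_2$, and those terms add up to $1$. The fourth vanishes only if $n_2\in\{n_1,n_3\}$, and those terms add up to $(2-1/N)\theta$.

(b) The first claim is Parseval's identity. Non-resonant exponentials are orthogonal to $\theta$, so $\iint|\theta|^4=\langle\Pi_5(\theta),\theta\rangle=2-1/N$. This is Zygmund's computation \cite{Z74}.

(c) We may assume $|\tau|\le N^{-2}$. The sequence $(e^{-in^2\tau})_{n\le N}$ then has total variation at most $1$. The partial sums of $\sum e^{iny}$ are bounded by $\pi/|y|$ for $|y|\le\pi$. Summation by parts gives $|\theta|\le N^{-1/2}\min(N,2\pi/|y|)$, and the last minimum has $L^{3/2}$ norm $O(N^{1/3})$.
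\end{proof}

For $\sigma\in\mathbb N$ and $j\in\{1,2\}$, the building block in the direction $x_j$ is
\[
\Theta(t,x)=\theta_N(\sigma^2t,\sigma x_j).
\]
It satisfies $L\Theta=0$ and $[\Theta]_j\le\sqrt N$. Moreover, $L(A\Theta)=(LA)\Theta$ whenever $A$ is independent of $x_j$.

Fix $N$, $F\in C_c^\infty(Q)$ and $\vs>0$. As $\sigma\to\infty$,
\begin{equation}\label{avg}
\begin{gathered}
\lim\|F\Theta\|_{L^3}\le2\|F\|_{L^3},\qquad \sup_t\|F\Theta(t)\|_{H^{-\vs}}\to0,\\
\sup_t\Big|\|F\Theta(t)\|_{L^2}^2-\|F(t)\|_{L^2}^2\Big|\to0 .
\end{gathered}
\end{equation}
The first statement holds because $|\Theta|^3$ converges weakly to its mean, which is at most $2^{3/4}$ by Lemma \ref{Lem-theta}(b). The other two hold because $\Theta$ and $|\Theta|^2-1$ are finite sums of exponentials whose $x_j$-frequencies are nonzero multiples of $\sigma$.

\subsection{Oscillation correctors}

The next lemma removes any source of the form $F\,\Pi_p(\Theta)$, including its resonant part.

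\begin{lemma}\label{Lem-corr}
Let $F_1,\dots,F_5\in C_c^\infty(Q)$, and let $\Theta$ have direction $x_j$. There is $v\in C_c^\infty(Q)$, with $z$-support contained in the union of those of the $F_p$, such that
\[
[v]_j\le C_N\sigma^{-1},\qquad
\Big\|Lv+\sum_{p=1}^5F_p\Pi_p(\Theta)\Big\|_{(j)}\le CN^{-1/6}+C_N\sigma^{-1}.
\]
Here $C$ depends only on $T$ and the $F_p$, while $C_N$ depends also on $N$.
\end{lemma}

\begin{proof}
Write $y=x_j$. By Lemma \ref{Lem-theta}(a), the source is a finite sum of terms $Fe^{i(\sigma ny-\sigma^2mt)}$ with $m\ne n^2$, plus the term $F\Theta$ with $F=\sum_pc_pF_p$. In the latter we split $F=F^0+\p_yG$, where $F^0$ is the average in $y$ and $G$ has zero average in $y$. We construct a corrector for each of the three kinds of terms and add them.

\emph{Non-resonant terms.} Let $E=e^{i(\sigma ny-\sigma^2mt)}$, so that $LE=\sigma^2(m-n^2)E$. Put
\[
v=-\frac{FE}{\sigma^2(m-n^2)},\qquad\text{which gives}\qquad
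Lv+FE=-\frac{(LF+2i\sigma n\,\p_yF)E}{\sigma^2(m-n^2)} .
\]
Both functions are $O(\sigma^{-1})$ in $[\,\cdot\,]_j$.

\emph{The term $(\p_yG)\Theta$.} For $1\le n\le N$ let $E_n=e^{i(\sigma ny-\sigma^2n^2t)}$, so that $LE_n=0$. Put
\[
v=-\frac{GE_n}{2i\sigma n},\qquad\text{which gives}\qquad
Lv+(\p_yG)E_n=-\frac{(LG)E_n}{2i\sigma n}.
\]
Again both functions are $O(\sigma^{-1})$ in $[\,\cdot\,]_j$.

\emph{The term $F^0\Theta$.} Take a smooth $2\pi$-periodic $\rho\ge0$ with mean $1$, supported where $\operatorname{dist}(\tau,2\pi\Z)\le N^{-2}$. Let $H$ be a periodic primitive of $1-\rho$, and put
\[
v=i\sigma^{-2}H(\sigma^2t)F^0\Theta .
\]
Since $F^0$ does not depend on $y$,
\begin{equation}\label{kick}
Lv+F^0\Theta=\rho(\sigma^2t)F^0\Theta+i\sigma^{-2}H(\sigma^2t)(LF^0)\Theta .
\end{equation}
Both $v$ and the last term are bounded by $C_N\sigma^{-2}$ in $[\,\cdot\,]_j$. For the remaining term we use \eqref{prod} with $g=\rho(\sigma^2t)\Theta$, together with Lemma \ref{Lem-theta}(c):
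\[
\|\rho(\sigma^2t)F^0\Theta\|_{(j)}\le C[F^0]_jN^{-1/6}\int_0^T\rho(\sigma^2t)\,dt\le C(T+2\pi)[F^0]_jN^{-1/6}.
\]
As $0\le c_p\le2$, the norm $[F^0]_j$ is bounded independently of $N$. None of the three constructions enlarges the $z$-support.
\end{proof}

\subsection{Interaction of the building blocks}

A single building block with envelope $A$ acts on the background as the potential $2|A|^2$.

\begin{lemma}[One wave]\label{Lem-one}
Let $u\in C^\infty(Q)$, let $A\in C_c^\infty(Q)$ be independent of $x_j$, and let $\ve,\vs>0$. There is $w\in C_c^\infty(Q)$, with $z$-support contained in that of $A$, such that
\begin{equation}\label{one1}
\big\|\E[u+w]-\E[u]+2\kappa|A|^2u\big\|_X\le\ve,\qquad \|w\|_{L^3}\le2\|A\|_{L^3}+\ve,
\end{equation}
and, for all $t\in(0,T)$,
\begin{gather}
\|w(t)\|_{L^2}\le\|A(t)\|_{L^2}+\ve,\qquad \|w(t)\|_{H^{-\vs}}\le\ve,\label{one2}\\
\Big|\|(u+w)(t)\|_{L^2}^2-\|u(t)\|_{L^2}^2-\|A(t)\|_{L^2}^2\Big|\le\ve .\label{one3}
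\end{gather}
\end{lemma}

\begin{proof}
Let $\Theta$ have direction $x_j$. Expanding the cubic term gives
\begin{equation}\label{exp1}
\E[u+A\Theta]=\E[u]-2\kappa|A|^2u+\sum_{p=1}^5F_p\Pi_p(\Theta),
\end{equation}
where
\[
F_1=LA-2\kappa|u|^2A,\quad F_2=-\kappa u^2\bar A,\quad F_3=-\kappa\bar uA^2,\quad F_4=-2\kappa|A|^2u,\quad F_5=-\kappa|A|^2A .
\]
These coefficients do not depend on $N$ or $\sigma$. Take $v$ from Lemma \ref{Lem-corr} and set $w=A\Theta+v$. By the product estimate for $[\,\cdot\,]_j$,
\[
[\cN(u+A\Theta+v)-\cN(u+A\Theta)]_j\le C_N\sigma^{-1}.
\]
The first norm in \eqref{one1} is therefore at most $CN^{-1/6}+C_N\sigma^{-1}$. We fix $N$ with $CN^{-1/6}\le\ve/2$ and then take $\sigma$ large.

The other bounds follow from \eqref{avg} and $\|v\|_{L^\infty}\to0$. For \eqref{one3} we also use that $u$ is smooth on the compact time support of $A$, so that $\sup_t|\langle u(t),w(t)\rangle|\to0$.
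\end{proof}

The envelope in Lemma \ref{Lem-one} may itself contain a building block in the other direction. This produces a term that does not involve the background.

\begin{lemma}[Three waves]\label{Lem-three}
Let $u\in C^\infty(Q)$ and $\ve,\vs>0$. Let $a,b,c\in C_c^\infty(Q)$, where $a$ is independent of $x_j$, and $b,c$ are independent of $x_{j^*}$. There is $w\in C_c^\infty(Q)$, with $z$-support contained in the union of those of $a,b,c$, such that
\begin{gather}
\big\|\E[u+w]-\E[u]+2\kappa\,ab\bar c+2\kappa(|a|^2+|b|^2+|c|^2)u\big\|_X\le\ve,\label{three1}\\
\|w\|_{L^3}\le4\big(\|a\|_{L^3}+\|b\|_{L^3}+\|c\|_{L^3}\big)+\ve,\label{three2}
\end{gather}
and, for all $t\in(0,T)$,
\begin{equation}\label{three3}
\|w(t)\|_{L^2}\le\|a(t)\|_{L^2}+\|b(t)\|_{L^2}+\|c(t)\|_{L^2}+\ve,\qquad \|w(t)\|_{H^{-\vs}}\le\ve .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta$ have direction $x_j$, and put
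\[
u'=u+a\Theta,\qquad B=b+c\,\Theta .
\]
The function $B$ is independent of $x_{j^*}$. Multiplying out,
\begin{align*}
|B|^2u'={}&(|b|^2+|c|^2)u+ab\bar c+(\bar bcu+|b|^2a)\Pi_1(\Theta)+b\bar cu\,\Pi_2(\Theta)\\
&+a\bar bc\,\Pi_3(\Theta)+(|c|^2u+ab\bar c)\Pi_4(\Theta)+a|c|^2\Pi_5(\Theta).
\end{align*}
Together with \eqref{exp1} for $A=a$, this gives
\[
\E[u']-2\kappa|B|^2u'=\E[u]-2\kappa\,ab\bar c-2\kappa(|a|^2+|b|^2+|c|^2)u+\sum_{p=1}^5F_p\Pi_p(\Theta),
\]
with new coefficients $F_p\in C_c^\infty(Q)$ independent of $N$ and $\sigma$. Let $v$ be the corrector of Lemma \ref{Lem-corr} for these coefficients, and put $u''=u'+v$. The functions $\cN(u'')-\cN(u')$ and $|B|^2v$ are bounded by $C_N\sigma^{-1}$ in $[\,\cdot\,]_j$. Taking first $N$ and then $\sigma$ large, we obtain
\begin{equation}\label{stage1}
\big\|\E[u'']-2\kappa|B|^2u''-\E[u]+2\kappa\,ab\bar c+2\kappa(|a|^2+|b|^2+|c|^2)u\big\|_X\le\ve/2 .
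\end{equation}
We also take $\sigma$ so large that $\|v\|_{L^\infty}\le\ve/20$, and that the norms of $a\Theta$ and $c\Theta$ obey the bounds given by \eqref{avg} up to an error $\ve/20$.

Now $u''$ and $B$ are fixed smooth functions. Apply Lemma \ref{Lem-one} in the direction $x_{j^*}$, with background $u''$, envelope $B$ and tolerance $\ve/2$. It gives $w'$ with
\[
\big\|\E[u''+w']-\E[u'']+2\kappa|B|^2u''\big\|_X\le\ve/2 .
\]
Set $w=a\Theta+v+w'$. Adding the last bound to \eqref{stage1} proves \eqref{three1}. The bounds \eqref{three2} and \eqref{three3} follow from \eqref{avg}, \eqref{one1} and \eqref{one2}, since
\[
\|B\|_{L^3}\le\|b\|_{L^3}+2\|c\|_{L^3}+\ve/20,\qquad \|B(t)\|_{L^2}\le\|b(t)\|_{L^2}+\|c(t)\|_{L^2}+\ve/20 .\qedhere
\]
\end{proof}

\subsection{Amplitudes}

From here to the end of \S\ref{Sec-res}, the data of Theorem \ref{Thm-iter} are fixed. Choose $\ve_1>0$ with
\begin{equation}\label{eps1}
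12(\|R\|_X+3\ve_1)^{1/3}\le12\|R\|_X^{1/3}+\ve/2 .
\end{equation}
Split $R$ almost optimally according to the definition of $X$, truncate the two Fourier series in \eqref{norm}, and approximate the coefficients by test functions. This gives finitely many functions
\[
R_\ell=r_\ell(z,x_{j_\ell})\,e^{ik_\ell x_{j_\ell^*}}\in C_c^\infty(Q),\qquad \ell=1,\dots,n,
\]
such that
\begin{equation}\label{atoms}
\Big\|R-\sum_\ell R_\ell\Big\|_X\le\ve/2,\qquad \sum_\ell\|R_\ell\|_{(j_\ell)}\le\|R\|_X+\ve_1 .
\end{equation}
Let $\zeta\in C_c^\infty((0,T))$, $0\le\zeta\le1$, be equal to $1$ on the time supports of all $R_\ell$. With $\delta=\ve_1/(nT)$, put
\[
\langle r_\ell\rangle=(|r_\ell|^2+\delta^2)^{1/2},\qquad \varrho_\ell(z)=\|\langle r_\ell\rangle(z,\cdot)\|_{L^{3/2}(\T)} .
\]
Both functions are smooth and positive. The amplitudes are
\[
a_\ell=\frac\kappa2\,\zeta\varrho_\ell^{1/3}e^{ik_\ell x_{j_\ell^*}},\qquad
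b_\ell=\varrho_\ell^{-1/6}\langle r_\ell\rangle^{-1/2}r_\ell,\qquad
c_\ell=\zeta\varrho_\ell^{-1/6}\langle r_\ell\rangle^{1/2}.
\]
They satisfy the hypotheses of Lemma \ref{Lem-three} with $j=j_\ell$, and
\begin{equation}\label{cancel}
2\kappa\,a_\ell b_\ell\bar c_\ell=R_\ell .
\end{equation}
Since $\int\langle r_\ell\rangle^{3/2}dx_{j_\ell}=\varrho_\ell^{3/2}$, each $f\in\{a_\ell,b_\ell,c_\ell\}$ obeys
\begin{equation}\label{amp}
\int_{\T^2}|f|^3\,dx_1dx_2\le\zeta\varrho_\ell .
\end{equation}
Finally, \eqref{atoms} and the choice of $\delta$ give
\begin{equation}\label{rho}
\sum_\ell\int\varrho_\ell\,dz\le\|R\|_X+2\ve_1 .
\end{equation}

\subsection{Temporal building blocks}

Temporal intermittency serves to suppress the last term in \eqref{three1}. Fix $G\in C_c^\infty((0,1))$ with $G\ge0$ and $\int_\R G^3=2\pi$. For a concentration parameter $\mu\ge n$, let $G_\ell$ be the $2\pi$-periodic function given on $[0,2\pi)$ by
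\[
G_\ell(y)=\mu^{1/3}G(\mu y-\ell+1).
\]
The $G_\ell$ have disjoint supports. The mean of $G_\ell^3$ is $1$, and the mean of $G_\ell^2$ is $C\mu^{-1/3}$. Thus $H_\ell(y)=\int_0^y(G_\ell^3-1)$ is periodic, and $|H_\ell|\le2\pi$.

For an oscillation parameter $\nu\ge1$, define
\[
(g_\ell,h_\ell)(z)=
\begin{cases}
(G_\ell,H_\ell)(\nu t),& d=2,\\
(G_\ell,H_\ell)(\nu t-x_3),& d\ge3 .
\end{cases}
\]
Then
\begin{equation}\label{g}
\p_th_\ell=\nu(g_\ell^3-1),\qquad \int g_\ell^2\,dz\le C\mu^{-1/3}.
\end{equation}
For $d\ge3$ the temporal shift depends on $x_3$. This gives the stronger bound
\begin{equation}\label{g3}
\int_{\T^d}g_\ell^2\,dx\le C\mu^{-1/3}\quad\text{for every }t .
\end{equation}

\subsection{The perturbation}

The temporal corrector is
\[
w^{(o)}=-i\nu^{-1}\sum_\ell h_\ell R_\ell,\qquad u^{(o)}=u+w^{(o)} .
\]
For each $\ell$, let $w_\ell$ be given by Lemma \ref{Lem-three} with direction $j_\ell$, background $u^{(o)}$, amplitudes $g_\ell a_\ell$, $g_\ell b_\ell$, $g_\ell c_\ell$, and tolerance $\ve_2$. The lemma applies because $g_\ell$ does not depend on $x_1$ or $x_2$. We set
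\[
w=w^{(o)}+\sum_\ell w_\ell .
\]
The $w_\ell$ have pairwise disjoint supports, and the time support of $w$ lies in $\supp\zeta$.

The parameters will be chosen in the following order: $\mu$ large, then $\nu$ large, then $\ve_2$ small. In \S\ref{Sec-res} the constants $C$ are independent of all three, and $C_\mu$ may depend on $\mu$.

\section{The new residual}\label{Sec-res}

\subsection{Decomposition of the residual}

Since the supports are disjoint,
\[
\E[u+w]-\E[u^{(o)}]=\sum_\ell\big(\E[u^{(o)}+w_\ell]-\E[u^{(o)}]\big).
\]
Using \eqref{cancel}, we can write
\begin{equation}\label{dec}
\E[u+w]-\E[u]+R=\Big(R-\sum_\ell R_\ell\Big)+R_{tem}+R_{int}+R_{osc}.
\end{equation}
The temporal error and the interaction error are
\begin{align*}
R_{tem}&=\E[u^{(o)}]-\E[u]-\sum_\ell(g_\ell^3-1)R_\ell,\\
R_{int}&=-2\kappa\sum_\ell g_\ell^2\big(|a_\ell|^2+|b_\ell|^2+|c_\ell|^2\big)u^{(o)} .
\end{align*}
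The oscillation error $R_{osc}$ is the sum over $\ell$ of the functions whose norm is estimated in \eqref{three1}.

\subsection{Verification of the estimate for the residual}

\emph{Temporal error.} By \eqref{g},
\[
R_{tem}=-i\nu^{-1}\sum_\ell\big(h_\ell LR_\ell+2\nabla h_\ell\cdot\nabla R_\ell+R_\ell\Delta h_\ell\big)-\kappa\big(\cN(u^{(o)})-\cN(u)\big).
\]
Spatial derivatives of $h_\ell$ are bounded independently of $\nu$, and $[w^{(o)}]_1\le C\nu^{-1}$. Hence
\[
\|R_{tem}\|_X\le C[R_{tem}]_1\le C_\mu\nu^{-1}.
\]

\emph{Interaction error.} The factor $(|a_\ell|^2+|b_\ell|^2+|c_\ell|^2)u^{(o)}$ is bounded in $[\,\cdot\,]_1$, uniformly in $\mu$ and $\nu$. By \eqref{prod} with $g=g_\ell^2$, and by \eqref{g},
\[
\|R_{int}\|_X\le C\mu^{-1/3}.
\]

\emph{Oscillation error.} By construction, $\|R_{osc}\|_X\le n\ve_2$.

Inserting these bounds and \eqref{atoms} into \eqref{dec}, we get
\begin{equation}\label{fin1}
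\|\E[u+w]-\E[u]+R\|_X\le\ve/2+C\mu^{-1/3}+C_\mu\nu^{-1}+n\ve_2 .
\end{equation}

\subsection{Verification of the estimates for the perturbation}

By \eqref{three2} and \eqref{amp},
\[
\|w_\ell\|_{L^3}\le12\Big(\int g_\ell^3\zeta\varrho_\ell\,dz\Big)^{1/3}+\ve_2 .
\]
Integration by parts in time, using \eqref{g}, shows that the integral differs from $\int\zeta\varrho_\ell\,dz$ by at most $C\nu^{-1}$. The cubes of the $L^3$ norms of the $w_\ell$ add up, because their supports are disjoint. So \eqref{rho} yields
\begin{equation}\label{fin2}
\|w\|_{L^3}\le12\big(\|R\|_X+2\ve_1+C\nu^{-1}\big)^{1/3}+C\nu^{-1}+n\ve_2 .
\end{equation}
Next, \eqref{three3} gives
\begin{equation}\label{fin3}
\sup_t\|w(t)\|_{H^{-\vs}}\le C\nu^{-1}+n\ve_2 .
\end{equation}
If $d\ge3$, then \eqref{three3} and \eqref{g3} give
\begin{equation}\label{fin4}
\sup_t\|w(t)\|_{L^2}\le C\mu^{-1/6}+C\nu^{-1}+n\ve_2 .
\end{equation}

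\section{Proof of the main results}\label{Sec-proof}

\noindent{\bf Proof of Theorem \ref{Thm-iter}.}
The function $\eta$ has a positive minimum on $\supp\zeta$, and $w$ vanishes at all other times. Choose $\mu$, $\nu$ and $\ve_2$ in this order. Then \eqref{fin1}--\eqref{fin4} and \eqref{eps1} give \eqref{it1}--\eqref{it4}. \hfill$\square$

\medskip
To start the iteration we need a first approximation with the prescribed endpoints and with residual in $X$.

\begin{lemma}\label{Lem-start}
Let $s>1/2$, $\varphi_0,\varphi_T\in H^s$ and $\psi\in C^\infty([0,T]\times\T^d)$. Let $e\in C([0,T])$ be positive on $(0,T)$, with $e(0)\ge\|\varphi_0\|_{L^2}^2$ and $e(T)\ge\|\varphi_T\|_{L^2}^2$. Then there is
\[
\chi\in C^\infty(Q)\cap C([0,T];H^s)\cap L^3,
\]
vanishing for $t\in[T/4,3T/4]$, such that
\[
\chi(0)=\varphi_0,\qquad \chi(T)=\varphi_T,\qquad \|\chi(t)\|_{L^2}^2<e(t)\ \text{ on }(0,T),\qquad \E[\psi+\chi]\in X .
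\]
\end{lemma}

\begin{proof}
We construct $\chi$ on $[0,T/4]$. The interval $[3T/4,T]$ is treated in the same way.

Put $\varphi^0=0$. For $k\ge1$, let $\varphi^k$ be $1-2^{-k}$ times a Fourier truncation of $\varphi_0$ that lies within $2^{-k}$ of $\varphi_0$ in $H^s$. Then $\varphi^k\to\varphi_0$ in $H^s$, and $\sum_k\|\varphi^{k+1}-\varphi^k\|_{H^s}<\infty$. Let $\xi$ be smooth and nonincreasing, with $\xi=1$ on $[0,1/2]$ and $\xi=0$ on $[1,\infty)$. For times $t_0\le T/4$ and $0<t_{k+1}\le t_k/2$, set
\[
\chi(t)=\sum_{k\ge0}\xi(t/t_k)(\varphi^{k+1}-\varphi^k).
\]
This function is smooth for $t>0$ and continuous in $H^s$ up to $t=0$, where it equals $\varphi_0$. Moreover $\p_t\chi\in L^1_tH^s_x$, so $\p_t\chi\in X$ by \eqref{emb}.

On $[t_{k+1},t_k]$, the function $\chi$ is a convex combination of $\varphi^k$ and $\varphi^{k+1}$. Hence $\|\chi(t)\|_{L^2}\le(1-2^{-k-1})\|\varphi_0\|_{L^2}$ there. On the same interval, $|\chi|^3$, $\Delta(\psi+\chi)$ and $\cN(\psi+\chi)$ are bounded by a constant $C_k$ that does not depend on the choice of the times. For the last two functions this also holds with two $x_2$-derivatives.

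Choose $t_k$ so small that $C_kt_k\le2^{-k}$ and
\[
(1-2^{-k-1})^2\|\varphi_0\|_{L^2}^2<e(t)\quad\text{for }0<t\le t_k .
\]
This is possible whether or not $\varphi_0$ vanishes. Summing \eqref{prod} over the intervals completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Thm-dense}.}
Choose a smooth $\psi$ with $\|\psi-\wt u\|_{C_tL^2_x}\le\ve/4$. Apply Lemma \ref{Lem-start} to the endpoint values of $\wt u-\psi$, with $e\equiv\ve^2/16$. Then $u_0=\psi+\chi$ has the endpoint values of $\wt u$, and $\|u_0-\wt u\|_{C_tL^2_x}\le\ve/2$.

Given $u_q$, apply Theorem \ref{Thm-iter} with $R=\E[u_q]$, tolerance $8^{-q}$, Sobolev index $\vs/(q+1)$ and $\eta\equiv2^{-q-2}\ve$. Call the result $w_{q+1}$, and set $u_{q+1}=u_q+w_{q+1}$. Then
\[
\|\E[u_{q+1}]\|_X\le8^{-q},\qquad \|w_{q+1}\|_{L^3}\le C2^{-q}.
\]
The sequence $u_q$ converges in $L^3$ and in $C([0,T];H^r)$ for every $r<0$. If $d\ge3$, it also converges in $C([0,T];L^2)$.

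Let $u$ be the limit. We have $\cN(u_q)\to\cN(u)$ and $\E[u_q]\to0$ in $L^1(Q)$, so $u$ is a weak solution. Property (i) holds because each $w_{q+1}$ has compact support in $Q$. Property (iii) follows by summing the bounds \eqref{it3} and \eqref{it4}. \hfill$\square$

\medskip
\noindent{\bf Proof of Corollary \ref{Cor-2D}.}
Let $\varphi$ be the datum and let $m\in\mathbb N$. Take a curve $\wt u\in C([0,1];L^2)$ with $\wt u(0)=\wt u(1)=\varphi$ and $\wt u(1/2)\equiv m$. Theorem \ref{Thm-dense} with $\ve=1/4$ gives a weak solution whose spatial mean at $t=1/2$ is within $1/4$ of $m$. These solutions are distinct, and they extend periodically to $\R$. If $\varphi=0$, they can also be extended by zero. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{Thm-mass}.}
Fix $\xi\in C_c^\infty((T/4,3T/4))$ with $0\le\xi\le1$ and $\xi(T/2)=1$. Let $m>0$ satisfy $m^2<\min_{[T/4,3T/4]}e$, and let $\ve_*>0$. We shall construct a solution with the required properties and with
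\begin{equation}\label{mean}
\big|\mathcal M(u)-m\big|\le\ve_*,\qquad\text{where }\ \mathcal M(u)=\Big|\int_{\T^d}u(T/2,x)\,dx\Big| .
\end{equation}
Since $m$ ranges over an interval and $\ve_*$ is arbitrary, this gives infinitely many solutions.

Let $u_0=m\xi+\chi$, where $\chi$ is given by Lemma \ref{Lem-start} with $\psi=m\xi$. Choose $\delta_0\ge\|\E[u_0]\|_X+\max e$, and put $\delta_q=8^{-q}\delta_0$. We construct $u_q$ such that
\begin{equation}\label{ind}
u_q-u_0\in C_c^\infty(Q),\qquad \|\E[u_q]\|_X\le\delta_q,\qquad 0<\gamma_q\le\delta_q\ \text{ on }(0,T),
\end{equation}
where $\gamma_q(t)=e(t)-\|u_q(t)\|_{L^2}^2$ is the mass gap. These conditions hold for $q=0$. Assume that they hold at level $q$. The constants below do not depend on $q$.

\smallskip
\emph{Step 1: adding mass.} The function $\gamma_q$ is continuous on $[0,T]$, positive inside and zero at both ends. So there is a real $a\in C_c^\infty((0,T))$ with
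\[
0<\gamma_q-a^2\le\delta_{q+1}/2\quad\text{on }(0,T).
\]
A wave with envelope $a$ will create the potential $2a^2$. We compensate for it beforehand by a change of gauge.

Choose $\beta\in C_c^\infty((0,T))$, $\beta\ge0$, with $\int\beta=2\int a^2$. We take its support so close to $T$ that $u_q=u_0$ there. Set
\[
\vartheta(t)=\kappa\int_0^t(\beta-2a^2)\,dt',\qquad u^\sharp=e^{i\vartheta}u_q .
\]
Then $\vartheta\in C_c^\infty((0,T))$, $|\vartheta|\le2T\delta_q$, and
\[
\E[u^\sharp]-2\kappa a^2u^\sharp=e^{i\vartheta}\big(\E[u_q]-\kappa\beta u_0\big).
\]
Since $u_0\in C([0,T];H^s)$, estimate \eqref{emb} gives $\|\beta u_0\|_X\le C\int\beta\le C\delta_q$.

Apply Lemma \ref{Lem-one} with background $u^\sharp$, envelope $A=a(t)$ and a small tolerance. Call the result $w'$, and put $u'=u^\sharp+w'$. Then
\[
\|\E[u']\|_X\le C\delta_q,\qquad \|w'\|_{L^3}+\|w'\|_{C_tL^2_x}\le C\delta_q^{1/2}.
\]
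The new gap $\gamma'=e-\|u'\|_{L^2}^2$ equals $\gamma_q-a^2$ outside $\supp a$. On the compact set $\supp a$ it is uniformly close to $\gamma_q-a^2$, by \eqref{one3}. If the tolerance is small enough, we thus have
\[
0<\gamma'\le\tfrac34\delta_{q+1}\quad\text{on }(0,T).
\]
The functional $\mathcal M$ is gauge invariant. By the negative Sobolev bound in \eqref{one2}, we may therefore also require $|\mathcal M(u')-\mathcal M(u_q)|\le2^{-q-2}\ve_*$.

\smallskip
\emph{Step 2: reducing the residual.} Choose a positive continuous function $\eta$ on $(0,T)$ with
\[
\eta\le\min\big(\delta_q^{1/2},2^{-q-2}\ve_*\big),\qquad
\eta\,\big(2\sqrt{\max e}+\eta\big)<\min\big(\gamma',\tfrac14\delta_{q+1}\big).
\]
Apply Theorem \ref{Thm-iter} to $u'$ with $R=\E[u']$, tolerance $\delta_{q+1}$ and this $\eta$. Call the result $w''$, and set $u_{q+1}=u'+w''$. By \eqref{it1} and \eqref{it4}, conditions \eqref{ind} hold at level $q+1$. Moreover,
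\begin{gather*}
\|u_{q+1}-u_q\|_{C_tL^2_x}\le C\delta_q^{1/2},\qquad
\|u_{q+1}-u_q\|_{L^3}\le2T\delta_q\|u_q\|_{L^3}+C\delta_q^{1/3},\\
|\mathcal M(u_{q+1})-\mathcal M(u_q)|\le2^{-q-1}\ve_* .
\end{gather*}

\smallskip
\emph{Step 3: passing to the limit.} The $L^3$ estimate shows first that $\|u_q\|_{L^3}$ is bounded, and then that $u_q$ converges in $L^3$. The sequence also converges in $C([0,T];L^2)$. Since $\E[u_q]\to0$ in $L^1(Q)$, the limit $u$ is a weak solution. It has the endpoint values $\varphi_0$ and $\varphi_T$. The gaps $\gamma_q$ tend to zero uniformly, so $\|u(t)\|_{L^2}^2=e(t)$ for every $t$. Finally, $\mathcal M(u_0)=m$ gives \eqref{mean}. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{Thm-cons}.}
Apply Theorem \ref{Thm-mass} with $T=1$, $\varphi_0=\varphi_T=\varphi$ and $e\equiv\|\varphi\|_{L^2}^2$. Extend each of the resulting solutions periodically in time. \hfill$\square$

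\end{document}
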